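\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,times}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]

\def\eps{\varepsilon}
\def\HH{{\mathbb H}}
\def\RR{{\mathbb R}}
\def\SS{{\mathbb S}}
\def\XX{{\mathbb X}}
\def\I{\mathcal I}
\def\one{{\mathbf 1}}
\def\sd{\mathbin{\triangle}}
\def\done{\hfill$\blacksquare$\medskip}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\tn}{tn}
\DeclareMathOperator{\Per}{Per}

\begin{document}

\title{Stability of the Riesz rearrangement inequality,\\
uniformly in dimension, curvature, and scale}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On Euclidean spaces, spheres, and hyperbolic spaces, the interaction of two
sets through a decreasing function of the distance is largest for concentric
balls. We prove, for sets of equal volume, that the deficit controls the square
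of the distance from a common ball. The coefficient is determined up to a
factor that is independent of the dimension, the curvature, the volume, and the
kernel, provided that the range of the kernel subtends an angle bounded below
$\pi/2$. The estimate therefore passes to the limits of the inequality. It
yields quantitative isoperimetric inequalities with a single absolute constant
in all three geometries, and the dimension-free quadratic stability of Borell's
noise stability inequality for sets of equal measure, without logarithmic loss.
The proof combines two-point rearrangements with a count of inversions, and
uses no regularity theory.
\end{abstract}

\section{Introduction}

In most applications of Riesz' rearrangement inequality, one of the three
functions is a fixed nonincreasing kernel $K$. For two sets $A$ and $B$, the
inequality then reads
\begin{equation}\label{eq:Riesz}
\I(A,B):=\int_A\int_B K\bigl(d(x,x')\bigr)\,d\lambda(x')\,d\lambda(x)
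\ \le\ \I(A^*,B^*)\ ,
\end{equation}
where $A^*$ and $B^*$ are concentric balls with the volumes of $A$ and $B$. In
this form it holds on spheres and hyperbolic spaces as well as on
$\RR^n$~\cite{BT,Beckner,Baernstein}. Draghici extended it to supermodular
integrands of several functions~\cite{Draghici}. Burchard and Hajaiej removed
the continuity assumptions on the integrand and found the equality
cases~\cite{BH}. For a strictly decreasing kernel, only concentric balls give
equality in Eq.~(\ref{eq:Riesz}).

Much of the strength of Eq.~(\ref{eq:Riesz}) lies in its limits. When the range
of the kernel shrinks to zero, it becomes the isoperimetric inequality. When
the dimension of the sphere tends to infinity, it becomes Borell's inequality
for Gaussian noise stability~\cite{Borell}. A description of the equality cases
does not survive such limits, and neither does a stability estimate with an
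uncontrolled constant. Accordingly, stability has been studied for each of these
inequalities separately, by quite different methods.

Is there one stability theorem for Eq.~(\ref{eq:Riesz}) that is as uniform as
the inequality itself? Small deformations of a ball show how large the
coefficient in a quadratic estimate can be at best. We prove that the same
coefficient, up to a fixed factor, is valid for arbitrary measurable sets.

\section{Statement of the results}

Let $\XX$ be $\RR^n$, $\SS^n$, or $\HH^n$ with $n\ge2$, and let $\sn\rho$ stand
for $\rho$, $\sin\rho$, or $\sinh\rho$, respectively. We write $d$ for the
distance and $\lambda$ for the volume. Consider measurable sets $A,B\subset\XX$
of the same volume $v$, with $0<v<\lambda(\XX)$, and let $a$ be the radius of
$A^*=B^*$. Their distance from the equality cases is
$$
\Delta(A,B):=\min_D\,\bigl\{\lambda(A\sd D)+\lambda(B\sd D)\bigr\}\ ,
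$$
where $D$ runs over all balls of volume $v$. A chord of $A^*$ of length $r$ is
seen from the center under the angle $\theta=\theta(r)$ given by
$\sn(r/2)=\sn a\,\sin(\theta/2)$. Put
$$
h(\theta):=\int_{\{\omega_1>\cos\theta\}}(1-\omega_1)\,d\omega\ ,
$$
where $d\omega$ is the uniform probability measure on $\SS^{n-1}$.

\begin{Theorem}\label{thm:main} {\bf (Uniform stability.)}\
For each $\bar\theta\in(0,\pi/2)$ there is a constant $c>0$, depending only on
$\bar\theta$, such that
\begin{equation}\label{eq:main}
\I(A^*,B^*)-\I(A,B)\ \ge\ c\,h\bigl(\theta(r)\bigr)\,\Delta(A,B)^2
\end{equation}
whenever $K=\one_{[0,r)}$ and $\theta(r)\le\bar\theta$. More generally, for every
nonnegative nonincreasing kernel with $\I(A^*,B^*)<\infty$,
\begin{equation}\label{eq:main-K}
\I(A^*,B^*)-\I(A,B)\ \ge\ c\,
\Bigl(\int_{\theta(r)\le\bar\theta}h\bigl(\theta(r)\bigr)\,|dK(r)|\Bigr)\,
\Delta(A,B)^2\ .
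\end{equation}

Eq.~(\ref{eq:main}) fails with $c=4$ for every choice of $\XX$, $v$, and $r$
with $\theta(r)\le\pi/2$. For $\theta(r)=\pi/2$, it cannot hold with a constant
independent of~$n$.
\end{Theorem}

The coefficient has a simple meaning: for $K=\one_{[0,r)}$, the number
$2h(\theta)$ is the second derivative of the maximal value $\I(A^*,A^*)$ with
respect to the volume. For $\theta\le\bar\theta$ it is of the order
$n^{-1/2}\sin^{n+1}\theta$.

The next two theorems follow by superposition and by taking limits. We denote
the perimeter by $\Per$, and the fractional perimeter on $\RR^n$ by
$\Per_s(A)=\int_A\int_{A^c}|x-x'|^{-n-s}$.

\begin{Theorem}\label{thm:iso} {\bf (Isoperimetric inequalities.)}\
There is an absolute constant $c>0$ such that
\begin{equation}\label{eq:iso}
\Per(A)-\Per(A^*)\ \ge\ \frac{c\,n}{\sn^2a\,\Per(A^*)}\ \Delta(A,A)^2
\end{equation}
on $\RR^n$, $\SS^n$, and $\HH^n$, and such that on $\RR^n$, for all $0<s<1$,
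\begin{equation}\label{eq:frac}
\frac{\Per_s(A)}{\Per_s(A^*)}-1\ \ge\ \frac{c\,s}{n}\,
\Bigl(\frac{\Delta(A,A)}{v}\Bigr)^2\ .
\end{equation}
\end{Theorem}

Let $\gamma$ be the standard Gaussian measure on $\RR^k$. The {\em noise
stability} of two sets is ${\mathcal S}_\kappa(A,B)=P(Y\in A,\,Y'\in B)$, where
$Y$ and $Y'$ are jointly Gaussian, each with law $\gamma$, and
$E(Y_iY'_j)=\kappa\delta_{ij}$.

\begin{Theorem}\label{thm:Gauss} {\bf (Gaussian noise stability.)}\
For each $\kappa_0>0$ there is a constant $c>0$ with the following property. If
$\kappa_0\le\kappa<1$, and $A,B\subset\RR^k$ have the same Gaussian measure as
$H=\{y_1>t\}$, then
$$
{\mathcal S}_\kappa(H,H)-{\mathcal S}_\kappa(A,B)\ \ge\
c\,\sqrt{1-\kappa}\ e^{\kappa t^2/(1+\kappa)}\,
\min_{H'}\bigl\{\gamma(A\sd H')+\gamma(B\sd H')\bigr\}^2\ ,
$$
where $H'$ runs over the half-spaces with $\gamma(H')=\gamma(H)$.
\end{Theorem}

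\section{Related work}

On $\RR^n$, the equality cases of Riesz' inequality were found by Lieb for
strictly decreasing kernels~\cite{Lieb}, and by Burchard in
general~\cite{Burchard}. Carlen-Maggi proved a stability estimate with a
non-optimal exponent~\cite{CM}. Quadratic estimates are due to
Burchard-Chambers~\cite{BC} and Fusco-Pratelli~\cite{FP} for Coulomb and Riesz
potentials, and to Christ~\cite{Christ} for three sets. Frank-Lieb gave a
version of Christ's theorem for densities~\cite{FL}, and Christ-O'Neill treated
the Brascamp-Lieb-Luttinger functionals~\cite{CO}. The results
of~\cite{Christ,FL} are the closest predecessors of Theorem~\ref{thm:main}. They
concern Euclidean space of a fixed dimension, with $r/a$ confined to a compact
subset of $(0,2)$, and so allow neither of the limits $r\to0$ and $n\to\infty$.

The quadratic isoperimetric estimate on $\RR^n$ is a theorem of
Fusco-Maggi-Pratelli~\cite{FMP}; a constant polynomial in $n$ was obtained
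in~\cite{FiMP}. The estimate was carried over to $\SS^n$ and $\HH^n$
in~\cite{BDF,BDS}, and to fractional perimeters in~\cite{F2M3}. These three
papers use the regularity of almost minimal surfaces and do not track the
dependence on the dimension.

In Gauss space, Mossel-Neeman proved the first dimension-free stability
estimate for Borell's inequality, and conjectured the optimal
exponent~\cite{MN}. Eldan obtained this exponent, for $A=B$, up to a logarithmic
factor~\cite{Eldan}. For the Gaussian perimeter, the logarithm was removed by
Barchiesi-Brancolini-Julin~\cite{BBJ}. Theorem~\ref{thm:Gauss} removes it for
noise stability.

\section{Outline of the arguments}

Fix a center, and call a pair of interacting points an {\em inversion} if the
outer point belongs to one of the sets while the inner point does not belong to
the other. After some preparations in Section~\ref{sec:balls}, we write the
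deficit in Section~\ref{sec:inv} as the measure of the inversions minus a linear
term. This is a nonlocal calibration in the sense of~\cite{Cabre}; its
counterpart for the perimeter appears in~\cite{FJ}. A chaining argument, modeled
on one of Bourgain-Brezis-Mironescu~\cite{BBM}, bounds inversions at a fixed
angle by inversions at the possibly much smaller angle $\theta$, with almost no
loss. In a thin layer around $\partial A^*$, a spectral gap then shows that the
inversions outweigh the linear term.

The main difficulty is the mass outside this layer, which is the subject of
Section~\ref{sec:far}. As in the work of
Dolbeault-Esteban-Figalli-Frank-Loss on the Sobolev inequality~\cite{DEFFL}, we
estimate it with the help of the original inequality. Holes can be cut off from
the boundary of the ball. For protrusions, this is too expensive in high
dimensions, and we transplant them to a much smaller ball instead.
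Submodularity, used as in Hamidoune's isoperimetric method~\cite{Hamidoune},
reduces the problem to protrusions that are either radial or of a definite
size.

Like Christ~\cite{Christ}, we pass from sets near a ball to arbitrary sets by
symmetrizing and stopping at the right moment. Section~\ref{sec:2pt} shows that
two-point rearrangements suffice for this, so that no continuous flow is needed.
The theorems are proved in Section~\ref{sec:proofs}.

\section{Caps and balls}\label{sec:balls}

Throughout, $c$ and $C$ are positive constants that depend at most on
$\bar\theta$. Further dependence is indicated by a subscript. Constants implied
by $O(\cdot)$, and thresholds implied by the words ``sufficiently small,'' never
depend on $\XX$, $n$, $v$, or $r$.

Integration over caps of angular radius $\vartheta$ in $\SS^{n-1}$ multiplies
the spherical harmonics of degree $l$ by a number $\mu_l(\vartheta)$. Thus
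$\mu_0$ is the measure of the cap, and $h=\mu_0-\mu_1$. Let $P_\vartheta$ be the
corresponding averaging operator, with eigenvalues $\mu_l/\mu_0$, and let
$g=h/\mu_0$. The Funk-Hecke formula, the differential equation of the Gegenbauer
polynomials, and Laplace's integral representation (see~\cite{Muller}) give
\begin{equation}\label{eq:mu}
\mu_l(\vartheta)=b_n\sin^{n-1}\!\vartheta\ \,
E\bigl(\cos\vartheta+i\xi\sin\vartheta\bigr)^{l-1}\qquad(l\ge1)\ .
\end{equation}
Here $\xi$ is a coordinate of a uniformly distributed point on $\SS^n$, and
$b_n=\frac12\int|\omega_1|\,d\omega$ is of the order $n^{-1/2}$.

\begin{lemma}\label{lem:caps} {\bf (Averages over caps.)}\
Let $0<\vartheta\le\pi/2$.

(a) We have $\frac16\sin^2\vartheta\le g(\vartheta)\le1-\cos\vartheta$ and
$g(\vartheta)=\frac{n-1}{2(n+1)}\vartheta^2(1+O(\vartheta^2))$.

(b) The ratio $|\mu_l|/\mu_0$ is at most $1-(1+\frac13\cos\vartheta)g(\vartheta)$
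for $l\ge2$, and at most $\frac12$ for $l\ge C\vartheta^{-2}$.

(c) If $|\phi|\le1$, the projection of $\phi$ onto degrees at most $l$ satisfies
$\|\phi^{\le l}\|_2^2\le3^l\|\phi\|_1^{3/2}$.
\end{lemma}

\noindent{\sc Proof.} (a) The number $g$ is the mean of $1-\omega_1$ over the cap.
The sine of the polar angle has a density proportional to
$s^{n-2}(1-s^2)^{-1/2}$ on $(0,\sin\vartheta)$. The last factor is increasing,
and equals $1+O(\vartheta^2)$ for small $\vartheta$. Without it, the second
moment would be $\frac{n-1}{n+1}\sin^2\vartheta$.

(b) Since $E\xi^2\le\frac13$, the expectation in Eq.~(\ref{eq:mu}) has modulus at
most $1-\frac13\sin^2\vartheta$ for $l\ge2$. Now use
$\mu_1/\mu_0=1-g\ge\cos\vartheta$ and $\sin^2\vartheta\ge g$. Since
$P(\xi^2>\frac34)\le\frac49$, the modulus is also at most
$\frac49+(1-\frac14\sin^2\vartheta)^{(l-1)/2}$.

(c) By the hypercontractivity of the Poisson semigroup~\cite{Beckner,Weissler},
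the components $\phi_l$ of $\phi$ satisfy
$\sum3^{-l}\|\phi_l\|_2^2\le\|\phi\|_{4/3}^2$. \done

Set $\nu=(n-1)/2$, and write $\mu_0(\vartheta)=\Psi(z)$ with
$z=\sin^2(\vartheta/2)$; for $z>1$ let $\Psi(z)=1$. On $(0,1)$, the derivative of
$\Psi$ is proportional to $(z(1-z))^{\nu-1}$, and hence
\begin{equation}\label{eq:log}
\frac{d\log\Psi}{d\log z}=\nu-(\nu-1)\Bigl\langle\frac{s}{1-s}\Bigr\rangle\ ,
\qquad
\frac{d\log h}{d\log z}=\nu+1-(\nu-1)\Bigl\langle\frac{s}{1-s}\Bigr\rangle\ .
\end{equation}
The brackets are averages over $0<s<z$ with respect to $d\Psi(s)$ and
$s\,d\Psi(s)$, respectively. It follows that
\begin{equation}\label{eq:doubling}
\Psi(pz)\le2p^\nu\,\Psi(z)\qquad(p\ge1)\ ;
\end{equation}
for $n=2$, use instead that $\Psi(z)=\frac2\pi\arcsin\sqrt z$.

We turn to $\XX$, and fix $v$ and $r$ with $\theta=\theta(r)\le\bar\theta$. We
abbreviate $h=h(\theta)$ and $z_0=\sin^2(\theta/2)$. On the sphere, both sides of
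Eq.~(\ref{eq:main}) are unchanged if $A$ and $B$ are replaced by their
complements, so we assume $a\le\pi/2$. Volume will be measured in units of $v$:
we write $|E|=\lambda(E)/v$, and integrals over subsets of $\XX$ refer to this
measure. Given a center $o$, let $D_\tau$ be the ball about $o$ with
$|D_\tau|=\tau$, and let $\rho(\tau)$ be its radius. In the polar coordinates
$x=(\tau,\omega)$ the measure is $d\tau\,d\omega$. Define
$$
S(\tau)=\Bigl(\frac{\sn\rho(\tau)}{\sn a}\Bigr)^{n-1},\qquad
\ell=\frac{v}{\Per(D_1)}\ ,\qquad
\Gamma^2=\frac{\sn^2a}{(n-1)\,\ell^2}\ .
$$
With dots denoting derivatives in $\tau$, and $\tn=\sn/\sn'$, we have
\begin{equation}\label{eq:S}
\dot\rho=\ell/S\ ,\qquad \dot S=(n-1)\,\ell/\tn\rho\ ,\qquad
\ddot S=-\Gamma^{-2}S^{-1-1/\nu}\ .
\end{equation}
On $\RR^n$ and $\HH^n$ we have $\ell\le\sn a/n$, and on $\HH^n$ also $\ell\le1$.
On $\SS^n$, the substitution $\sin\rho=\sin a\sin\psi$ gives
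$\ell\le\sin a\int_0^{\pi/2}\sin^{n-1}\psi\,d\psi$. In all cases
$\Gamma^2\ge\frac12$. By Eq.~(\ref{eq:S}), $S$ is concave and $S^2+2\tau^2$ is
convex. Since $S$ increases from $0$ to $1$ on $[0,1]$,
\begin{equation}\label{eq:S-bounds}
\min\{\tau,2-\tau\}\le S\le\max\{\tau,1\}\quad\mbox{on }[0,2]\ ,\qquad
S^2\le3\tau\quad\mbox{on }[0,1]\ .
\end{equation}

By the law of cosines, two points $(\tau,\omega)$ and $(\tau',\omega')$ with
radii $\rho,\rho'$ have distance less than $r$ if and only if
$\sin^2\frac12\angle(\omega,\omega')<Z(\tau,\tau')$, where
\begin{equation}\label{eq:Z}
Z(\tau,\tau')=z_0\,\zeta\,\bigl(S(\tau)S(\tau')\bigr)^{-1/(n-1)},\qquad
\zeta=\Bigl[1-\frac{\sn^2((\rho-\rho')/2)}{\sn^2(r/2)}\Bigr]_+\ .
\end{equation}
Let $\Theta(\tau,\tau')\in[0,\pi]$ be the angle with
$\sin^2(\Theta/2)=\min\{Z,1\}$. The bounds on $\ell$ and $S$ imply
\begin{equation}\label{eq:zeta}
1-\zeta\le\frac{C\,|\tau-\tau'|^2}{n\,t^2\theta^2}
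\qquad\bigl(\tau,\tau'\in[t,2-t],\ |\tau-\tau'|\le t\bigr)\ .
\end{equation}

We normalize the functional for $K=\one_{[0,r)}$ as $I(A,B)=\I(A,B)/(hv^2)$, and
write $I(E)=I(E,E)$. Its radial kernel, the potential of $D_t$, and the boundary
value of this potential are
$$
k(\tau,\tau')=\frac{\Psi(Z(\tau,\tau'))}{h}\ ,\qquad
U_t(\tau)=\int_0^tk(\tau,\tau')\,d\tau'\ ,\qquad W(t)=U_t(t)\ .
$$
In this notation, Eq.~(\ref{eq:Riesz}) gives
\begin{equation}\label{eq:J}
I(E)\le J(|E|)\ ,\qquad J(t):=I(D_t)=2\int_0^tW\ .
\end{equation}

\begin{lemma}\label{lem:W} {\bf (Potential of a ball.)}\

(a) The function $U_t$ is nonincreasing, and
$0\le\dot W(\tau)=h(\Theta(\tau,\tau))/h\le C\max\{1,S(\tau)^{-3}\}$. Near
$\tau=1$ we have $\dot W=1+O(|\tau-1|)$.

(b) For all $\tau$, $|U_1(\tau)-W(1)|\ge c\min\{|\tau-1|,1\}$.

(c) Given $M$, there is a $t\in(0,1)$ such that $W(1)-W(t)\ge M$ whenever
$\theta$ is sufficiently small.

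(d) Given $\eps,\theta_0>0$, there is a $t>0$ such that $W(t)\le\eps$ whenever
$\theta\ge\theta_0$.
\end{lemma}

\noindent{\sc Proof.} (a) Moving $x=(\tau,\omega)$ outward has the same effect on
the potential as moving $D_t$ the opposite way, with normal velocity
$-\omega\cdot\omega'$ at $(t,\omega')$. Therefore
\begin{equation}\label{eq:dU}
\dot U_t(\tau)=-\frac{S(t)}{S(\tau)}\,\frac{\mu_1(\Theta(\tau,t))}{h}\le0\ .
\end{equation}
Adding $\partial_tU_t=\mu_0(\Theta)/h$ yields the formula for $\dot W$. The bounds
follow from Eqs.~(\ref{eq:log}), (\ref{eq:doubling}), and
Lemma~\ref{lem:caps}(a).

(b) For $|\tau-1|\le c\theta$ with a small $c$, Eqs.~(\ref{eq:Z})
and~(\ref{eq:zeta}) show that $Z(\tau,1)/z_0$ differs from $1$ by a small multiple
of $1/n$. By Eqs.~(\ref{eq:mu}) and~(\ref{eq:dU}),
$-\dot U_1\ge c\mu_1(\theta)/h\ge c\theta^{-2}$ on this interval. Elsewhere use
monotonicity.

(c) Fix $t$. For small $\theta$, Eq.~(\ref{eq:log}) gives
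$\dot W\ge\frac12S^{-1-1/\nu}$ on $[t,1]$, and so $-\ddot S\le4\dot W$. Suppose that
$W(1)-W(t)<M$. Since $\dot S(1)\le1$, we obtain $\dot S\le1+4M$ and
$S(\tau)\le\sqrt{3t}+(1+4M)\tau$ on $[t,1]$. If $t$ was chosen small enough, this
contradicts $\frac12\int_t^1d\tau/S\le M$.

(d) For $n\le4$ we have $k\le1/h\le C_{\theta_0}$. For $n\ge5$, the first
logarithmic derivative in Eq.~(\ref{eq:log}) is at most $\nu(1-g/4)$ for
$z\ge z_0$, where $g=g(\theta)$. Hence
$k(\tau,\tau')\le g^{-1}(\tau\tau')^{-(1-g/4)/2}$ for $\tau,\tau'\le1$, and
$W(t)\le2g^{-1}t^{g/4}$. \done

\section{Inversions}\label{sec:inv}

The measure of the inversions of two sets is
$$
X(A,B):=\frac1h\iint_{\tau>\tau',\ d(x,x')<r}
\bigl\{\one_A(x)\one_{B^c}(x')+\one_B(x)\one_{A^c}(x')\bigr\}\,dx\,dx'\ .
$$
We write $X(A)=X(A,A)$, and denote by $X_T$ the contribution of the pairs where
both $\tau$ and $\tau'$ lie in an interval $T$. Splitting $I(A,B)$ according to
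which point is farther from the center gives
\begin{equation}\label{eq:identity}
I(A,B)=\int_AW+\int_BW-X(A,B)\ .
\end{equation}
In particular, if $|A|=|B|=1$, the deficit is
\begin{equation}\label{eq:deficit}
\delta(A,B):=J(1)-I(A,B)
=X(A,B)-\int_{A\sd D_1}\!|W-W(1)|-\int_{B\sd D_1}\!|W-W(1)|\ .
\end{equation}
Since the product of two numbers is supermodular, a pointwise comparison of the
integrands shows that
\begin{equation}\label{eq:super}
2X(A,B)\ge X(A\cup B)+X(A\cap B)\ .
\end{equation}

For an interval $T$ and a level $t\in T$, define
$$
\phi_A(\omega)=\int_T(\one_A-\one_{D_t})\,d\tau\ ,\qquad
L_A=\iint_{\tau\in T}|\one_A-\one_{D_t}|\,|\tau-t|\,d\tau\,d\omega\ .
$$
Pushing the mass on each ray towards the level $t$ shows that
$\|\phi_A\|_2^2\le2L_A$.

\begin{lemma}\label{lem:layer} {\bf (Inversions in a layer.)}\
Let $N$ be an odd integer, and let $0<N\vartheta\le\pi/2$. If
$\Theta(\tau,\tau')\ge\vartheta$ for all $\tau,\tau'\in T$ with
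$|\tau-\tau'|\le|T|/N$, then
$$
X_T(A,B)\ \ge\ \frac{\mu_0(\vartheta)}{hN^2}\,
\bigl\{L_A+L_B-\langle\phi_A,P_{N\vartheta}\phi_B\rangle\bigr\}\ .
$$
\end{lemma}

\noindent{\sc Proof.} Let $\pi_\vartheta$ be the uniform distribution on the pairs
$(\omega,\omega')$ that enclose an angle less than $\vartheta$. We first construct
random points $\omega^0,\dots,\omega^N$ such that consecutive pairs have the law
$\pi_\vartheta$, and $(\omega^0,\omega^N)$ has the law $\pi_{N\vartheta}$. For $N=1$
or $n=2$, take equal steps along a great circle. Otherwise, since
$\sin N\psi/\sin\psi$ is decreasing, the angles $\psi$ under $\pi_\vartheta$ and
$\psi'$ under $\pi_{N\vartheta}$ can be coupled so that $\psi'\le N\psi$. Take $N$
steps of length $\psi$ between points of a circle in $\SS^2$, with the radius
chosen so that the endpoints have distance $\psi'$, and apply a uniformly random
rotation.

Now set
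$$
e_\vartheta(s)=\int_{\tau,\,\tau-s\in T}\int\bigl\{
\one_A(\tau,\omega)\one_{B^c}(\tau-s,\omega')
+\one_B(\tau,\omega)\one_{A^c}(\tau-s,\omega')\bigr\}\,d\pi_\vartheta\,d\tau\ .
$$
Consider the points $x_i=(\tau-is/N,\omega^i)$, and test them alternately for
membership in $A$ and in $B$. If $x_0\in A$ and $x_N\notin B$, then some
successful test is followed by a failure. The same holds with $A$ and $B$
exchanged, and so $e_{N\vartheta}(s)\le Ne_\vartheta(s/N)$. By assumption,
$$
X_T(A,B)\ge\frac{\mu_0(\vartheta)}{h}\int_0^{|T|/N}e_\vartheta
\ge\frac{\mu_0(\vartheta)}{hN^2}\int_0^{|T|}e_{N\vartheta}\ .
$$
To evaluate the last integral, exchange $\omega$ and $\omega'$ in the second term
of $e_{N\vartheta}$. With $p=\one_A(\cdot,\omega)$ and $q=\one_B(\cdot,\omega')$, the
integration over $s$ and $\tau$ gives
$$
\int_T(p+q)(\tau-\min T)\,d\tau-\int_Tp\,\int_Tq
=\int_T(p+q-2\cdot\one_{\tau<t})(\tau-t)\,d\tau-\phi_A(\omega)\phi_B(\omega')\ .
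$$
Averaging with respect to $\pi_{N\vartheta}$ completes the proof. \done

We call a set $E$ {\em one-sided} for $D_t$ if it lies either inside or outside
$D_t$. The cost of removing or adding it is
\begin{equation}\label{eq:Q}
Q_t(E):=2\int_E|U_t-W(t)|-I(E)=X(D_t\sd E)-2\int_E|W-W(t)|\ .
\end{equation}
Both expressions equal $J(t)\pm2W(t)|E|-I(D_t\sd E)$, with the upper sign for an
outer set; the second one by Eq.~(\ref{eq:identity}). Thus Eq.~(\ref{eq:J}) and
Lemma~\ref{lem:W}(a) give
\begin{equation}\label{eq:Q-lower}
Q_t(E)\ge-C|E|^2
\end{equation}
for small $|E|$, as long as $t$ stays in a fixed compact subset of $(0,2)$.

We write $Q=Q_1$. Let $E$ be one-sided for $D_1$, let $t$ be a level on the same
side, and let $E_t$ be the part of $E$ beyond $t$. By the second formula in
Eq.~(\ref{eq:Q}),
\begin{equation}\label{eq:shift}
Q(E)\ \ge\ Q_t(E_t)+X'-2\,|W(t)-W(1)|\,|E|\ ,
\end{equation}
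where $X'\ge0$ counts the inversions of $D_1\sd E$ that have at least one point
between the levels $1$ and $t$.

Finally, if $t$ is close to $1$, we may {\em renormalize} by taking $D_t$ as the
reference ball. If $D_t$ exceeds a hemisphere we take its complement, which
exchanges inside and outside. By the first formula in Eq.~(\ref{eq:Q}), this
multiplies $Q_t(E)$, $|E|$, $|\tau-t|$, and $\theta$ by factors $1+O(|t-1|)$.

\section{Mass far from the boundary}\label{sec:far}

We first show that, for small angles, a set of low cost must have a fixed
fraction of its mass at moderate levels.

\begin{lemma}\label{lem:tight} {\bf (Tightness.)}\
There are constants $\tau_0\in(0,\frac14)$ and $C_1$ with the following property.
If $E$ is one-sided for $D_1$, and $\theta$ and $m=|E|$ are sufficiently small,
then
\begin{equation}\label{eq:tight}
m\le Q(E)+C_1\hat m\ ,\qquad
\hat m:=\bigl|E\cap\{\tau_0\le\tau\le\tfrac32\}\bigr|\ .
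\end{equation}
\end{lemma}

\noindent{\sc Proof.} {\em The radial kernel:} Let $u=|\rho-\rho'|/\ell$, so that
$|d\tau'|=S(\tau')\,du$ for fixed $\tau$. The function $j(u)=\Psi(z_0\zeta)/h$,
extended by zero for $\ell u\ge r$, is nonincreasing. By Eq.~(\ref{eq:doubling}),
\begin{equation}\label{eq:kj}
\tfrac12\min\{1,p\}\,j(u)\le k(\tau,\tau')\le2\max\{1,p\}\,j(u)\ ,\qquad
p=\bigl(S(\tau)S(\tau')\bigr)^{-1/2}.
\end{equation}
Put $\Lambda=\int_0^1u\,j(u)\,du$. Then $j(u)\le2\Lambda$ for $u\ge1$. Treating
$u\le1$ and $u>1$ separately and using Eq.~(\ref{eq:S-bounds}), we obtain
\begin{equation}\label{eq:flux}
\int_0^\tau k(\tau,\tau')(\tau-\tau')\,d\tau'\le C_t\Lambda
\qquad(0<t\le\tau\le\tfrac32)\ .
\end{equation}
For small $\theta$, Eq.~(\ref{eq:log}) gives
$j(u)\le j(0)\zeta^{\nu/2}\le C\theta^{-2}\exp(-cu^2/(\Gamma\theta)^2)$. Therefore
\begin{equation}\label{eq:Lambda}
\Lambda\le C\Gamma^2\ .
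\end{equation}
In what follows, $M$ is a large number. By Lemma~\ref{lem:W}(c), we may assume
that $W(1)-W(m)\ge M$.

\medskip{\em Inner sets:} Let $t\in[\frac34,1]$. Since $I(E_t)\le2|E_t|W(m)$ by
Eq.~(\ref{eq:J}), Eqs.~(\ref{eq:Q}) and~(\ref{eq:shift}) yield
\begin{equation}\label{eq:inner}
Q(E)+Cm\ge2\int_{E_t}\bigl(U_t-2W(1)+M\bigr)\ .
\end{equation}
Let $\Phi(s)=I(D_s,D_t\setminus D_s)$, so that $\int_0^sU_t=J(s)+\Phi(s)$. By
Eqs.~(\ref{eq:kj}) and~(\ref{eq:S-bounds}), we have
$\Phi(\frac12)\ge c\int_0^{1/4}uj\,du\ge c\Lambda$. The pairs with $u\le1$
contribute at most $2S(s)^{1/2}\Lambda$ to $\Phi(s)$, and the others at most
$16s^{1/2}\Lambda$. We can therefore fix $\tau_0$ so that
$\Phi(\tau_0)\le\frac12\Phi(\frac12)$. Comparing the nonincreasing function $U_t$
with its mean over $[\tau_0,\frac12]$ gives
\begin{equation}\label{eq:deep}
U_t(\tau)\ge2W(\tau_0)+c\Lambda\qquad(\tau\le\tau_0)\ .
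\end{equation}

For $\tau_0\le\tau<t$, write
$U_t(\tau)-2W(\tau)=\int_\tau^tk\,d\tau'-\int_0^\tau k\,d\tau'$. We match each level
$\tau'\in[\tau_0/2,\tau]$ with the level above $\tau$ that has the same value of
$u$. For fixed $u$, the weight $k(\tau,\tau')S(\tau')$ is proportional to
$\Psi(Z)/Z^{n-1}$, which decreases in $Z\le\frac12$ by Eq.~(\ref{eq:log}). Hence
the contribution of $\tau'$ is compensated, provided its partner lies below $t$.
For each $\tau'<\tau$, the values $t\in(\tau,1]$ for which it is not compensated
form a set of length at most $C(\tau-\tau')$. By Eq.~(\ref{eq:flux}),
\begin{equation}\label{eq:shallow}
\int_{3/4}^1\one_{t>\tau}\bigl(U_t(\tau)-2W(\tau)\bigr)\,dt\ge-C\Lambda
\qquad(\tau_0\le\tau\le1)\ .
\end{equation}
We average Eq.~(\ref{eq:inner}) over $t$, and insert Eqs.~(\ref{eq:deep})
and~(\ref{eq:shallow}). Since $W(1)-W(\tau_0)\le C$,
$$
Q(E)\ge2(c\Lambda+M)(m-\hat m)-C\Lambda\hat m-Cm\ .
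$$
If $\hat m/m$ is below a small constant and $M$ is large, this gives $Q(E)\ge m$.
Otherwise Eq.~(\ref{eq:tight}) follows from Eq.~(\ref{eq:Q-lower}) for large
$C_1$.

\medskip{\em Outer sets, bounded $\Gamma$:} Let $t\in[\frac98,\frac54]$. For any
subset $F\subset D_t$, Eqs.~(\ref{eq:Q}) and~(\ref{eq:shift}) yield
\begin{equation}\label{eq:foot}
Q(E)+Cm\ge2W(t)|E_t|-\bigl\{I(F\cup E_t)-I(F)\bigr\}-2I(E_t,D_t\setminus F)\ .
\end{equation}
Let $f(\tau)=\int\one_E(\tau,\omega)\,d\omega$, and let $\bar U(\tau)$ be the mean of
$\one_{t<\tau}U_t(\tau)$ over $t$. Taking $F=\emptyset$ and averaging, we find
\begin{equation}\label{eq:cut}
Q(E)+Cm\ge2M(m-\hat m)-2\int f\,\bar U\,d\tau\ .
\end{equation}
By Eq.~(\ref{eq:flux}) and the monotonicity of $U_t$, we have $\bar U\le C\Lambda$
everywhere. In view of Eq.~(\ref{eq:Lambda}), this proves Eq.~(\ref{eq:tight})
for $\Gamma\le\Gamma_0$, with $M$, $C_1$, and the thresholds depending on
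$\Gamma_0$. It remains to find a constant $\Gamma_0$ such that the lemma holds
for outer sets when $\Gamma>\Gamma_0$.

\medskip{\em Reduction to two kinds of outer sets:} We choose constants in the
following order. First $M$ is large, compared with the constants $C$ below.
Next, $m_1<\frac1{12}$ is so small that $W(1)-W(2m_1)\ge M$ for small $\theta$,
and that $Q(E)\ge-|E|$ for $|E|\le m_1$. We put $w=m_1/24$. Finally, $C_1$ and
$\Gamma_0$ are large and $\theta$ is small, depending on $w$.

The functional $\tilde Q(E)=Q(E)+C_1\hat m-m$ on outer sets is invariant under
rotations about $o$. By the first formula in Eq.~(\ref{eq:Q}), it is submodular:
$\tilde Q(E\cup E')+\tilde Q(E\cap E')\le\tilde Q(E)+\tilde Q(E')$. Suppose that its
infimum over $|E|\le m_1$ is negative. We claim that it is then negative on a set
with $|E|\le m_1$ which is either radial or has $|E|\ge m_1/3$.

Assume that there is no set of the second kind. Among all minimizing sequences
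$E^i$, choose one for which $\lim|E^i|$ is maximal; it exists by a diagonal
argument. For any rotations $R_i$, the sets $E^i\cup R_iE^i$ are eventually
admissible, and by submodularity they form another minimizing sequence. Hence
$\sup_R|RE^i\setminus E^i|\to0$. Averaging over $R$ shows that the densities of
$E^i$ satisfy $\int f_i(1-f_i)\,d\tau\to0$. The symmetric difference between $E^i$
and the radial set $\{f_i>\frac12\}$ therefore tends to zero in measure. Since
$\tilde Q$ is Lipschitz continuous for fixed $\XX$, $v$, and $r$, the claim follows.

Let $E$ be such a set. We replace its slices on the spheres about $o$ by caps of
the same measure, centered on the $\omega_1$-axis. By Eq.~(\ref{eq:Riesz}) on
$\SS^{n-1}$, this does not decrease $I(E)$, so that still $\tilde Q(E)<0$. Thus
\begin{equation}\label{eq:contra}
Q(E)<m\ ,\qquad \hat m\le2m/C_1\ .
\end{equation}
By Eqs.~(\ref{eq:Q-lower}) and~(\ref{eq:shift}) at the level $\frac32$, the
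inversions whose inner point has $1\le\tau'\le\frac32$ satisfy $X'\le Cm$. In
particular,
\begin{equation}\label{eq:radial-inv}
\iint_{1<\tau'<3/2,\ \tau>\tau'}k(\tau,\tau')\,[f(\tau)-f(\tau')]_+\,d\tau\,d\tau'
\le Cm\ .
\end{equation}

\medskip{\em Radial inversions:} We next show that
\begin{equation}\label{eq:Hardy}
\int[f-8\hat m]_+\,\bar U\,d\tau\le Cm\ .
\end{equation}
Note that $8\hat m$ bounds the means of $f$ over $[1,\frac98]$ and over
$[\frac54,\frac32]$. For $\tau''\le\frac54\le\tau'\le\frac32<\tau$,
Eqs.~(\ref{eq:doubling}) and~(\ref{eq:Z}) give
$k(\tau,\tau'')\le CS(\tau'')^{-1/2}k(\tau,\tau')$, and so
$\bar U(\tau)\le Ck(\tau,\tau')$. The part $\tau>\frac32$ of Eq.~(\ref{eq:Hardy})
now follows from Eq.~(\ref{eq:radial-inv}) and Jensen's inequality.

The layer $1\le\tau\le\frac32$ has length at most $1$ in the coordinate
$y=\rho/\ell$. Let $e(u)=\int[f(y+u)-f(y)]_+\,dy$, with both points in the layer.
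Then $e(Nu)\le Ne(u)$ for all positive integers $N$, which implies
$u_0^2\int_0^1e\le4\int_0^{u_0}e$ for $0<u_0\le1$. Since $j$ is nonincreasing,
$\Lambda\int_0^1e\le2\int_0^1je$. The right hand side is at most $Cm$ by
Eqs.~(\ref{eq:kj}) and~(\ref{eq:radial-inv}). Jensen's inequality gives
$\Lambda\int_{9/8}^{3/2}[f-8\hat m]_+\le Cm$, and Eq.~(\ref{eq:Hardy}) is proved.

If $E$ is radial, then $f$ takes only the values $0$ and $1$, so that
$f\le2[f-8\hat m]_+$. Eqs.~(\ref{eq:cut}) and~(\ref{eq:Hardy}) then contradict
Eq.~(\ref{eq:contra}). We are left with the case $m_1/3\le m\le m_1$.

\medskip{\em Transplanting $E$ to a small ball:} Fix $t\in[\frac98,\frac54]$, and
define $\psi\in(0,\pi/2)$ by $\sin^{n-1}\psi=w$. By Eq.~(\ref{eq:S-bounds}) and
concavity, $\dot S(m_1)\ge\frac12$. By Eq.~(\ref{eq:S}),
$|\ddot S|\le C_w\Gamma^{-2}$ on $[m_1,t]$. If $\Gamma_0$ is large, then
\begin{equation}\label{eq:tn}
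\frac{\tn\rho(m_1)}{\tn\rho(t)}=\frac{\dot S(t)}{\dot S(m_1)}
>\sqrt{1-w^2}\ge\cos\psi\ .
\end{equation}
In particular $\dot S(t)>0$, so that $D_t$ is convex. Let $x_0\in\partial D_t$ make
the angle $\psi$ with the axis, and let $p$ be its projection onto the axis. In
the right triangle $opx_0$,
$$
\sn d(p,x_0)=\sn\rho(t)\,\sin\psi\ ,\qquad \tn d(o,p)=\tn\rho(t)\,\cos\psi\ .
$$
By Eq.~(\ref{eq:S-bounds}), the ball $D''$ about $p$ through $x_0$ has
$|D''|\le S(t)w\le2w<m_1$. Hence there is a ball $D'$ through $x_0$ with
$|D'|=m_1$ whose center lies between $o$ and $p$. It contains $o$, because
$d(o,p)<\rho(m_1)$ by Eq.~(\ref{eq:tn}). Being convex, it contains the whole
sector of $D_t$ within angle $\psi$ of the axis. The three balls have collinear
centers and a common boundary point, so $D'\subset D_t\cup D''$. Put
$$
F=D'\cap D_t\ ,\qquad w'=|D'\setminus D_t|\le2w\le m/4\ .
$$
Then $|E_t|-w'\ge m/2$. Two applications of Eq.~(\ref{eq:J}) give
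\begin{align*}
I(D')-I(F)&\le I(D'\cup D_t)-I(D_t)\le2w'\,W(t+w')\ ,\\
I(F\cup E_t)-I(D')&\le2\bigl(|E_t|-w'\bigr)W(2m_1)\ .
\end{align*}
With these, Eq.~(\ref{eq:foot}) becomes
\begin{equation}\label{eq:transplant}
Q(E)+Cm\ge Mm-2I(E_t,D_t\setminus F)\ .
\end{equation}

To estimate the last term, define $\psi_0<\psi$ by $\sin^{n-1}\psi_0=w/2$. By the
Cauchy-Schwarz inequality, $\mu_0(\psi_0)\ge n\mu_1(\psi_0)^2\ge cw^2$, which
exceeds $8\hat m$ if $C_1$ is large. The part of $E$ outside the cone of angle
$\psi_0$ thus has density at most $[f-8\hat m]_+$. By Eq.~(\ref{eq:Hardy}), it
contributes at most $Cm$ to the mean of $I(E_t,D_t\setminus F)$ over $t$.

Now let $x=(\tau,\omega)\in E_t$ lie inside this cone. Moving $x$ radially to
$\partial D_t$ can only increase the potential of $D_t\setminus F$ at $x$, since
$D_t$ is convex, and $r<\pi/2$ on the sphere. The definitions of $\psi$ and
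$\psi_0$ imply
$$
\cos\psi_0\le C_wn^{-1/2}\ ,\qquad\cos\psi_0-\cos\psi\ge c_wn^{-1/2}\ .
$$
A random point $\omega'$ at angle $\vartheta\le\pi/2$ from $\omega$ has
$\omega'_1\ge\cos\psi_0\cos\vartheta-\vartheta|\xi'|$, where $\xi'$ is a coordinate on
$\SS^{n-2}$. Since $E\xi'^4\le Cn^{-2}$, the probability that $\omega'_1\le\cos\psi$
is at most $C_w\vartheta^4$ for small $\vartheta$, and hence for all $\vartheta$. The
potential of $D_t\setminus F$ at $x$ is therefore at most
$$
C_w\int k(t,\tau')Z(t,\tau')^2\,d\tau'
\le C_w\,\theta^2\int S(\tau')^{-1/2-1/\nu}\,d\tau'\ ,
$$
where $\tau'$ runs over the levels that meet $D_t\setminus F$. For $n\ge6$, the
last integral is bounded by Eq.~(\ref{eq:S-bounds}). For $n\le5$, a large value
of $\Gamma$ occurs only on $\HH^n$ with large $a$. There, $d(o,p)\le C_w$ and
$\rho(m_1)\ge a-C_w$. So $F$ contains the ball of radius $a-C_w$ about $o$, and
$S\ge c_w$ on the domain of integration.

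In either case, averaging Eq.~(\ref{eq:transplant}) over $t$ gives
$Q(E)\ge(M-C-C_w\theta^2)\,m$. This contradicts Eq.~(\ref{eq:contra}), and proves
the lemma. \done

\begin{lemma}\label{lem:far} {\bf (Linear cost.)}\
There are constants $c_0,\eta_0>0$ with the following property. Let $\eps>0$ and
$|t-1|\le\eta_0$. If $E$ is one-sided for $D_t$, and $|E|$ is sufficiently small
in terms of $\eps$ and $\bar\theta$, then
$$
Q_t(E)\ge c_0\int_E\min\{|\tau-t|,1\}-\eps|E|\ .
$$
\end{lemma}

\noindent{\sc Proof.} After renormalizing and slightly increasing $\bar\theta$, we
may take $t=1$. Let $m=|E|$.

\medskip{\em Small angles:} Fix a small $\eta\le\tau_0/4$, and let $\beta=C'\eta$
with a large constant $C'$. For $\theta\le\beta$, choose an odd $N$ with
$\beta\le N\theta\le3\beta$. Consider an interval
$T\subset[\tau_0/4,2-\tau_0/4]$ of length $\eta$ on the same side of $1$ as $E$. By
Eqs.~(\ref{eq:Z}) and~(\ref{eq:zeta}), Lemma~\ref{lem:layer} applies with
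$$
\sin^2(\vartheta/2)=z_0\,(1-1/n)\,4^{-1/(n-1)}\ ,
$$
and $\mu_0(\vartheta)\ge c\mu_0(\theta)$ by Eq.~(\ref{eq:doubling}). We use it for
$A=B=D_1\sd E$, taking as reference level the endpoint of $T$ that is closer to
$1$. By Lemma~\ref{lem:caps}(b) and~(c),
$\langle\phi_A,P_{N\vartheta}\phi_A\rangle\le L_A+C_\eta m^{3/2}$. Therefore
$$
L_A\le C\eta^2X_T(A)+C_\eta m^{3/2}\ .
$$
The mass of $E$ in the half of $T$ farther from $1$ is at most $2L_A/\eta$. We sum
over intervals spaced $\eta/2$ apart. By Eqs.~(\ref{eq:Q-lower})
and~(\ref{eq:shift}), $\sum X_T(A)\le2Q(E)+Cm$, and so
\begin{equation}\label{eq:middle}
\bigl|E\cap\{\eta\le|\tau-1|\le1-\tau_0/2\}\bigr|
\le C\eta\,\bigl([Q(E)]_++m\bigr)+C_\eta m^{3/2}\ .
\end{equation}
Let $E'$ be the part of $E$ beyond the level $1\pm\eta$. Its cost at this level is
at most $Q(E)+C\eta m$ by Eq.~(\ref{eq:shift}). We renormalize and apply
Lemma~\ref{lem:tight} to $E'$. The term $\hat m$ is controlled by
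Eq.~(\ref{eq:middle}), and we arrive at
$$
\int_E\min\{|\tau-1|,1\}\le\eta m+|E'|
\le C\,[Q(E)]_++C\eta m+C_\eta m^{3/2}\ .
$$
Choose $\eta$ small in terms of $\eps$, and recall Eq.~(\ref{eq:Q-lower}). This
proves the claim for $\theta\le\theta_0$, where $\theta_0$ depends on $\eps$, but
$c_0$ does not.

\medskip{\em Angles $\theta\ge\theta_0$:} By Eq.~(\ref{eq:J}) and
Lemma~\ref{lem:W}(d), we have $I(E)\le2mW(m)\le\eps m$ for small $m$. The claim
follows from the first formula in Eq.~(\ref{eq:Q}) and Lemma~\ref{lem:W}(b),
whose constant does not depend on $\theta_0$. \done

\section{Two-point rearrangements}\label{sec:2pt}

Let $H$ be a half-space of $\XX$, and $\sigma$ the reflection at its boundary. The
{\em two-point rearrangement} $A^H$ agrees with $A\cup\sigma A$ on $H$, and with
$A\cap\sigma A$ on the complement of $H$. It preserves volume, depends
continuously on $H$ in measure, and satisfies $I(A^H,B^H)\ge I(A,B)$;
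see~\cite[Section~6]{BH}. Moreover, a suitable sequence of two-point
rearrangements takes $A$ and $B$ simultaneously to $A^*$ and $B^*$, in the sense
of convergence in measure~\cite{BT,BS,BF}.

Write $\alpha(A,B)=\Delta(A,B)/v$. A single rearrangement may reduce $\alpha$
drastically, but not all of them can.

\begin{lemma}\label{lem:2pt} {\bf (Persistence of asymmetry.)}\
If $|A|=|B|=1$, there is a half-space $H$ with
$\alpha(A^H,B^H)\ge\alpha(A,B)^2/8$.
\end{lemma}

\noindent{\sc Proof.} Choose the center $o$ so that $D_1$ attains the minimum in
$\alpha(A,B)$. Put $E_A=A\sd D_1$ and $E_B=B\sd D_1$, and let $\sigma$ fix $o$. The
rearrangement only permutes the values of $\one_A$ at $x$ and $\sigma x$. Hence,
for every ball $D$ with $|D|=1$,
$$
|A\sd D|+|A\sd\sigma D|=|A^H\sd D|+|A^H\sd\sigma D|
\le2|A^H\sd D|+|A\sd\sigma A|\ .
$$
The last term equals $2|E_A|-2|E_A\cap\sigma E_A|$. We add the corresponding
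inequality for $B$. The left hand sides sum to at least
$2\alpha(A,B)=2|E_A|+2|E_B|$, and it follows that
$$
\alpha(A^H,B^H)\ge|E_A\cap\sigma E_A|+|E_B\cap\sigma E_B|\ .
$$
Now choose the normal of $H$ at $o$ uniformly at random. The image $\omega'$ of a
direction $\omega$ under $\sigma$ has a density proportional to
$|\omega-\omega'|^{2-n}$, which is a positive semidefinite kernel. A subset of
$\SS^{n-1}$ of measure $f$ therefore meets its mirror image in measure at least
$f^2$, on average. Half of $E_A$ lies in $D_1$. By Jensen's inequality in
$\tau\in[0,1]$, the mean of $|E_A\cap\sigma E_A|$ is at least $|E_A|^2/4$. The same
holds for $E_B$, and the claim follows. \done

\section{Proof of the main results}\label{sec:proofs}

\noindent{\sc Proof of Theorem~\ref{thm:main}.}\
In normalized form, Eq.~(\ref{eq:main}) says that $\delta(A,B)\ge c\,\alpha(A,B)^2$.

\medskip{\em Choice of the center:} Assume first that $\alpha=\alpha(A,B)$ is
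small. Let $\chi(\rho)$ be the truncation of $\rho$ to the interval
$[\rho(\frac12),\rho(\frac32)]$, and choose $o$ to minimize
$$
\int_A\chi\bigl(d(x,o)\bigr)\,dx-\int_{D_1}\chi\bigl(d(x,o)\bigr)\,dx
=\int_{A\sd D_1}|\chi-a|\ .
$$
The second integral on the left does not depend on $o$. The integrand on the
right is comparable to $\ell\min\{|\tau-1|,\frac12\}$, so the minimum lies between
$c\ell|A\sd D_1|^2$ and $C\ell\alpha$. Consequently, the function
$$
m(s)=\bigl|(A\sd D_1)\cap\{|\tau-1|>s\}\bigr|
+\bigl|(B\sd D_1)\cap\{|\tau-1|>s\}\bigr|
$$
satisfies $\alpha\le m(0)\le C\sqrt\alpha$. Differentiating with respect to $o$
gives
\begin{equation}\label{eq:center}
\int_{A\cap\{|\tau-1|<1/2\}}\omega\ d\tau\,d\omega=0\ .
\end{equation}

\medskip{\em The boundary layer:} Let $\beta>0$ be small. If $\theta\ge\beta$, set
$N=1$; otherwise choose an odd $N$ with $\beta\le N\theta\le3\beta$. Let
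$T=[1-\eta,1+\eta]$ for a small $\eta$. By Eqs.~(\ref{eq:Z}) and~(\ref{eq:zeta}),
Lemma~\ref{lem:layer} applies with $t=1$ and
$\sin^2(\vartheta/2)=z_0(1-C_\beta\eta/n)$. Put $L=L_A+L_B$. Since
$\|\phi_A\|_2\|\phi_B\|_2\le L$, Lemma~\ref{lem:caps}(b) yields
$$
X_T(A,B)\ge\frac{h(\vartheta)}{h}\cdot\frac{g(N\vartheta)}{N^2g(\vartheta)}\cdot
\Bigl(1+\frac{\cos N\vartheta}{3}\Bigr)L
-C_\beta\,\|\phi_A^{\le1}\|_2\,\|\phi_B\|_2\ .
$$
The first factor is at least $1-C_\beta\eta$ by Eq.~(\ref{eq:log}). The second
equals $1$ if $N=1$, and $1+O(\beta^2)$ otherwise. We fix $\beta$, and then
decrease $\eta_0$, so that for some $c_1\in(0,1)$ and all $\eta\le\eta_0$ the
coefficient of $L$ is at least $1+3c_1$, while $\dot W\le1+c_1$ on $T$.

The mean of $\phi_A$ has modulus at most $m(\eta)$, because $|A|=1$. By
Eq.~(\ref{eq:center}), the component of $\phi_A$ of degree one is opposite to that
of $\int_{\eta<|\tau-1|<1/2}(\one_A-\one_{D_1})\,d\tau$. Lemma~\ref{lem:caps}(c)
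gives $\|\phi_A^{\le1}\|_2^2\le Cm(\eta)^{3/2}$. Since $\|\phi_B\|_2^2\le2L$, we
conclude that
\begin{equation}\label{eq:near}
X_T(A,B)\ge(1+2c_1)L-Cm(\eta)^{3/2}\ .
\end{equation}

\medskip{\em Sets close to a ball:} We retain in $X(A,B)$ only the inversions with
both points in $T$, both above $T$, or both below $T$. Let $t=1\pm\eta$, and let
$E$ and $E'$ be the parts of $A\sd D_1$ and $B\sd D_1$ beyond this level. By
Eqs.~(\ref{eq:super}) and~(\ref{eq:Q}), the inversions beyond $t$ contribute at
least
$$
\tfrac12\bigl\{Q_t(E\cup E')+Q_t(E\cap E')\bigr\}
+\int_E|W-W(t)|+\int_{E'}|W-W(t)|\ .
$$
We insert this and Eq.~(\ref{eq:near}) into Eq.~(\ref{eq:deficit}), and apply
Lemma~\ref{lem:far}. Since $|W(t)-W(1)|\le2\eta$,
$$
\delta(A,B)\ge c_1L+\frac{c_0}2\int_\eta^1m(s)\,ds
-\Bigl(2\eta+\eps+C\sqrt{m(0)}\Bigr)m(\eta)\ .
$$
Here $L=\int_0^\eta m(s)\,ds-\eta m(\eta)$. Put $c_2=\min\{c_1,c_0/2\}$, and take
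$\eps=\eta_1:=\eta_0e^{-10/c_2}$. There is a constant $\alpha_0\in(0,1)$ such that
for $\alpha\le\alpha_0$,
$$
\delta(A,B)\ge c_2\int_0^1m(s)\,ds-5\eta\,m(\eta)\qquad(\eta_1\le\eta\le\eta_0)\ .
$$
Averaging with respect to $d\eta/\eta$, and using $m(s)\ge m(0)-4s$, we obtain
\begin{equation}\label{eq:local}
\delta(A,B)\ge\frac{c_2}2\int_0^1m(s)\,ds\ge\frac{c_2}{16}\,\alpha(A,B)^2\ .
\end{equation}

\medskip{\em Arbitrary sets:} Suppose that $\alpha(A,B)>\alpha_0$. Along a sequence
of two-point rearrangements converging to $(A^*,B^*)$, we find a pair $(A',B')$
and a half-space $H$ such that
$\alpha(A',B')>\alpha_0\ge\alpha(A'^H,B'^H)$. The space of half-spaces is
connected. By Lemma~\ref{lem:2pt} and the intermediate value theorem, we can
change $H$ so that
$$
\alpha_0^2/8\le\alpha(A'^H,B'^H)\le\alpha_0\ .
$$
Then $\delta(A,B)\ge\delta(A'^H,B'^H)\ge c\alpha_0^4$ by Eq.~(\ref{eq:local}). Since
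$\alpha(A,B)\le4$, this completes the proof of Eq.~(\ref{eq:main}). A general
kernel is, up to an additive constant, the superposition
$\int\one_{[0,r)}\,|dK(r)|$ almost everywhere. Every $r$ contributes a nonnegative
deficit by Eq.~(\ref{eq:Riesz}), and Eq.~(\ref{eq:main-K}) follows.

\medskip{\em Optimality:} Fix $\XX$, $v$, and $r$, and let
$A=B=\{\tau<1+\eps\phi(\omega)\}$ with $\phi=\omega_1\omega_2$. As $\eps\to0$,
Eq.~(\ref{eq:deficit}) and the computation at the end of the proof of
Lemma~\ref{lem:layer} give
$$
\delta(A,A)\sim\eps^2\,\frac{\mu_1(\theta)-\mu_2(\theta)}{h}\,\|\phi\|_2^2
=\eps^2\,\frac{\mu_1(\theta)(1-\cos\theta)}{h\,n(n+2)}\ .
$$
To first order, moving the ball changes $\phi$ by a linear function. Since $\phi$
is even, this does not decrease its $L^1$-norm, and
$\alpha(A,A)\sim2\eps\|\phi\|_1=4\eps/(\pi n)$. By Lemma~\ref{lem:caps}(a), the
limit of $\delta/\alpha^2$ is at most $\frac{3\pi^2}{8}\mu_1(\theta)/\mu_0(\theta)$.
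This is less than $4$, and it is $O(n^{-1/2})$ for $\theta=\pi/2$. \done

\noindent{\sc Proof of Theorem~\ref{thm:iso}.}\
Let $\Pi_r(A)=\I(A,A^c)$ for $K=\one_{[0,r)}$. The left hand side of
Eq.~(\ref{eq:main}) with $B=A$ equals $\Pi_r(A)-\Pi_r(A^*)$. Approximating $\one_A$
by smooth functions, integrating along geodesics, and using the invariance of the
Liouville measure, we see that
$$
\Pi_r(A)\le b_n\,s_{n-1}\Per(A)\int_0^rt\sn^{n-1}t\,dt\ ,
$$
where $s_{n-1}$ is the area of $\SS^{n-1}$. For a ball, the two sides are
asymptotically equal as $r\to0$. In the same limit,
$h\sim\frac{n-1}{2(n+1)}\,b_n\,(r/\sn a)^{n+1}$. Dividing Eq.~(\ref{eq:main}) by
$r^{n+1}$ and using $\Per(A^*)=s_{n-1}\sn^{n-1}a$ yields Eq.~(\ref{eq:iso}).

On $\RR^n$, we have $\Per_s=\int\Pi_r\,|dK(r)|$ with $K(r)=r^{-n-s}$. The formula
for $\dot W$ in Lemma~\ref{lem:W}(a) is valid for all $r$, if we set
$\theta(r)=\pi$ for $r\ge2a$. It says that the second derivative of $\Pi_r(A^*)$
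in $v$ equals $-2h(\theta(r))$. Since $\Per_s(A^*)$ is proportional to
$v^{1-s/n}$,
$$
2\int_0^\infty h\bigl(\theta(r)\bigr)\,|dK(r)|
=\frac sn\Bigl(1-\frac sn\Bigr)\frac{\Per_s(A^*)}{v^2}\ .
$$
On $(0,2a)$, the function $r^{-n-1}h(\theta(r))$ is nonincreasing for $n\ge3$ by
Eq.~(\ref{eq:log}), and comparable to a constant for $n=2$. For $r\ge2a$ we have
$h=1$. Hence the interval $(0,a]$ carries a fixed fraction of the integral, and
Eq.~(\ref{eq:frac}) follows from Eq.~(\ref{eq:main}) with $\bar\theta=\pi/3$. \done

\noindent{\sc Proof of Theorem~\ref{thm:Gauss}.}\
Since Eq.~(\ref{eq:main}) is homogeneous, we may normalize $\lambda$ to be a
probability measure on $\SS^n$. Let $A_n=\{x:\sqrt n\,(x_1,\dots,x_k)\in A\}$.
Define $B_n$ likewise, and modify it on a set of measure $o(1)$ so that the
volumes agree. Recall that any fixed number of coordinates of $\sqrt n\,x$
converges in total variation to a standard Gaussian vector~\cite{DF}.

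Take $r=\arccos\kappa$, and let $V_n$ be the measure of a ball of radius $r$. If
$(x,x')$ is uniformly distributed on $\{d(x,x')<r\}$, then $x\cdot x'\to\kappa$ in
probability, and the first $k$ coordinates of $\sqrt n\,x$ and $\sqrt n\,x'$
converge in law to $(Y,Y')$. As the marginals converge in total variation, the
deficit of $(A_n,B_n)$ divided by $V_n$ tends to
${\mathcal S}_\kappa(H,H)-{\mathcal S}_\kappa(A,B)$.

We have $\sqrt n\cos a\to t$, and therefore $\theta\to r$. Thus
Theorem~\ref{thm:main} applies for large $n$, with
$\bar\theta=\arccos(\kappa_0/2)$. By Laplace's method,
$$
\frac{h(\theta)}{V_n}\sim(1-\kappa)\,\frac{\sin^{n-1}\theta}{\sin^nr}
\ \longrightarrow\ \sqrt{\frac{1-\kappa}{1+\kappa}}\ e^{\kappa t^2/(1+\kappa)}\ .
$$
After a rotation of the remaining coordinates, the center of any ball lies in
$\RR^{k+1}$. Hence $\Delta(A_n,B_n)$ tends to the distance $\Delta'$ of
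$(A\times\RR,B\times\RR)$ from a common half-space of the same measure in
$\RR^{k+1}$. Some slice $H''\subset\RR^k$ of the optimal half-space satisfies
$\gamma(A\sd H'')+\gamma(B\sd H'')\le\Delta'$. Enlarging or shrinking $H''$ to a
half-space of measure $\gamma(H)$ at most doubles this sum. \done

\section{Concluding remarks}

The proof gives more than Eq.~(\ref{eq:main}). The first inequality in
Eq.~(\ref{eq:local}) extends, with a smaller constant, to all pairs of sets,
because $\delta(A,B)$ is bounded below when $\alpha(A,B)>\alpha_0$. Thus there is
always a center about which
$$
\delta(A,B)\ge c\int\bigl(\one_{A\sd D_1}+\one_{B\sd D_1}\bigr)
\min\{|\tau-1|,1\}\ .
$$
The integral on the right is the sum of the deficits of $\one_A$ and $\one_B$ in
the Hardy-Littlewood inequality, tested against the radially decreasing function
$[2-\tau]_+$. In this sense, the Riesz deficit dominates a Hardy-Littlewood
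deficit linearly.

Applied to level sets, Theorem~\ref{thm:main} gives a remainder term in the
extended Riesz inequality of~\cite{BH} for two equimeasurable functions and the
integrand $F(y_1,y_2)=\min\{y_1,y_2\}$. General supermodular integrands couple
level sets of different volumes, which we have not treated. We have also not
determined the best coefficient for angles near or above $\pi/2$. The second
variation at the ball suggests that it remains of the order
$n^{-1/2}\sin^{n+1}\theta$.

\end{document}
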